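\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Fb}{\overline{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Sharp Rates of Stochastic Homogenization for Fully Nonlinear Uniformly Parabolic Equations in Media with Finite Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove error estimates with explicit exponents for the stochastic homogenization of fully nonlinear uniformly parabolic equations. The medium has a finite range of dependence in time, and no decay of correlations in space is assumed. Up to logarithms, the approximate correctors have size $\ve$, and the homogenization error is at most $\ve^{1/2}$ when the limit is $C^{2,1}$. Neither result requires convexity. The first exponent is optimal, and so is the second in dimensions $d\geq 2$. For convex or concave operators, and for all operators when $d=1$, every exponent below $1/2$ holds for arbitrary Lipschitz data.
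\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the homogenization error for the problem
\begin{equation}\label{hom}
\begin{cases}
u^{\ve}_{t}-F(D^{2}u^{\ve},x/\ve,t/\ve^{2},\omega)=0&\text{in } D_{T}=D\times(0,T],\\
u^{\ve}=g&\text{on }\partial_{p}D_{T}.
\end{cases}
\end{equation}
Here $D\subset\RR^{d}$ is a bounded domain with a uniform exterior cone condition, $g$ is Lipschitz in the parabolic metric, and $F$ is a random uniformly elliptic operator. Lin \cite{L} proved that in a stationary ergodic medium $u^{\ve}$ converges almost surely to the solution of a deterministic problem
\begin{equation}\label{limit}
u_{t}-\Fb(D^{2}u)=0\quad\text{in } D_{T},\qquad u=g\quad\text{on }\partial_{p}D_{T},
\end{equation}
and obtained the rate $\ve^{c|\ln\ve|^{-2/3}}$ under a logarithmic mixing hypothesis. Lin and Smart \cite{LS} obtained a rate $\ve^{\beta}$ for media with a finite range of dependence in space and time. Their exponent depends on the ellipticity constants and is not explicit.

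We ask for a finite range of dependence in time only; see (F1)--(F4) below. Our main result gives exponents which depend neither on the ellipticity nor on the dimension.

\begin{theorem}\label{main}
Assume \textup{(F1)--(F4)}. For $0<\ve\leq\frac12$ and $\mu\geq 2+|\ln\ve|$, the estimate
\begin{equation}\label{rate}
\PP\left[\|u^{\ve}-u\|_{L^{\infty}(D_{T})}>C\mu^{k}\ve^{\beta}\right]\leq e^{-\mu}
\end{equation}
holds in each of the following cases. In the first two, $D$ satisfies a uniform exterior ball condition.
\begin{enumerate}[(i)]
\item $u\in C^{2,\gamma}(\overline{D_{T}})$ with $0<\gamma\leq1$, and $\beta=\gamma/(1+\gamma)$. In particular $\beta=\frac12$ if $u\in C^{2,1}$.
\item $\Fb$ is convex or concave, or $d=1$, and $\beta$ is any number in $(0,\frac12)$.
\item No further hypothesis is made, and $\beta>0$ depends on $d$, the ellipticity and the cone condition.
\end{enumerate}
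The exponent $k$ depends only on $d$ and the ellipticity. The constant $C$ depends also on $D_T$, $\|g\|_{C^{0,1}}$, $\beta$ and, in case \textup{(i)}, $\|u\|_{C^{2,\gamma}}$.
\end{theorem}

Case (ii) includes all Bellman equations, because $\Fb$ inherits convexity from $F$. With $\mu$ a multiple of $|\ln\ve|$, case (i) gives the rate $\ve^{1/2}|\ln\ve|^{k}$ outside an event whose probability is any given power of $\ve$, and hence also in expectation. The periodic theory suggests that smooth solutions should have an error of order $\ve$. This is false, and the exponent $\frac12$ is the correct one.

\begin{theorem}\label{sharp}
Let $d\geq2$, $0<\lambda<1<\Lambda$ and $D_T=B_1\times(0,1]$. Let $f$ be a positive function with $f(\ve)\to0$ as $\ve\to0$. There is an operator $F$ satisfying \textup{(F1)--(F4)} such that the polynomial $u=\frac16x_{2}^{3}+tx_{2}$ solves \eqref{limit} with $g=u$, and
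\[
\EE\|u^{\ve}-u\|_{L^{\infty}(D_{T})}\geq f(\ve)\,\ve^{1/2}\qquad\text{along a sequence }\ve\to0.
\]
\end{theorem}

Theorem \ref{main} rests on an optimal bound for the approximate correctors of \cite{CSW,L}, which solve
\begin{equation}\label{cell}
\partial_t w_{\ve}-F(M+D^{2}w_{\ve},x/\ve,t/\ve^{2},\omega)=-\Fb(M)\quad\text{in }Q_{1},\qquad w_{\ve}=0\quad\text{on }\partial_{p}Q_{1}.
\end{equation}

\begin{theorem}\label{corr}
Assume \textup{(F1)--(F4)}. There is $k=k(d,\lambda,\Lambda)$ such that, for all $M\in\mathbb S^{d}$, $0<\ve\leq\frac12$ and $\mu\geq2+|\ln\ve|$,
\[
\PP\left[\|w_{\ve}\|_{L^{\infty}(Q_{1})}>(1+|M|)\mu^{k}\ve\right]\leq e^{-\mu}.
\]
In every dimension there is an example with $\EE\|w_\ve\|_{L^\infty(Q_1)}\geq c\,\ve$.
\end{theorem}

These results have limits. We do not know whether the exponent $\frac12$ persists when $d\geq2$, $\Fb$ is neither convex nor concave, and $u$ is not $C^{2,1}$. There the new content of (iii) is only the removal of spatial independence. The operator in Theorem \ref{sharp} is not convex and does not decorrelate in space, so better exponents may hold under either additional hypothesis. The stochastic integrability in \eqref{rate} is weaker than that proved in \cite{LS} for a small exponent $\beta$. Finally, we do not treat the long-range correlations in time allowed in \cite{L}.

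\medskip
\noindent\textbf{Corrector Strategy.} Let $W$ solve the unscaled equation in the whole space with zero initial data. If $W$ changed by $O(1)$ in each unit of time, then revealing the medium one time slab after another would give a martingale with bounded increments, and $W(0,t)$ would fluctuate by $O(\sqrt t)$. No such bound on the increments is available a priori, so we prove the two statements together. Fluctuations of size $t^{1-b}$, combined with the $C^{1,\alpha}$ estimate for \eqref{limit}, give increments of size $t^{(1-\alpha)/2-b}$. These in turn give fluctuations of size $t^{1-b-\alpha/2}$. Finitely many rounds lead from $b=0$ to $b=\frac12$, and the ellipticity affects only the number of rounds.

\medskip
\noindent\textbf{Rates Strategy.} On a cylinder of radius $r$, the correctors cost $\ve/r$, and replacing $u$ by its Taylor polynomial costs $r^{\gamma}$. This gives (i). In case (ii), $u$ need only be $C^{2,\alpha}$ for a small $\alpha$. We show that the second cost is nevertheless almost $r$, by building a bounded barrier which absorbs the third derivatives of $u$. When $r=\ve^{1/2}$, the variation of $D^{2}u$ across the cylinder can be as large as the random Hessian of the corrector. The operator in Theorem \ref{sharp} detects their interaction.

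\medskip
\noindent\textbf{General Assumptions.} Let $\MM^{\pm}$ be the Pucci operators with constants $0<\lambda\leq\Lambda$. We suppress $\omega$ from now on.
\begin{enumerate}[(F1)]
\item \emph{Stationarity.} The law of $F$ is invariant under translations of $(y,s)\in\RR^{d+1}$.
\item \emph{Finite memory.} For each $s_{0}$, the restrictions of $F$ to $\{s\leq s_{0}\}$ and to $\{s\geq s_{0}+1\}$ are independent.
\item \emph{Uniform ellipticity.} $\MM^{-}(M-N)\leq F(M,y,s)-F(N,y,s)\leq\MM^{+}(M-N)$.
\item \emph{Boundedness and regularity.} $F$ is continuous, $|F(0,y,s)|\leq1$, and the comparison principle holds for viscosity solutions of $w_{s}=F(D^{2}w,y,s)$ in bounded cylinders.
\end{enumerate}
The two constants $1$ are normalizations. Comparison holds under the regularity hypothesis of \cite{L,LS}, so the media considered in \cite{LS} satisfy (F1)--(F4) after scaling.

\medskip
\noindent\textbf{Literature Review.} The elliptic theory is due to Caffarelli, Souganidis and Wang \cite{CSW} (qualitative), Caffarelli and Souganidis \cite{CS} (logarithmic rate), and Armstrong and Smart \cite{AS} (algebraic rate). Optimal estimates are known for linear elliptic equations in nondivergence form \cite{AL,GT}. For divergence form equations, see \cite{ABM,GX} in the linear parabolic case and \cite{FN} in the nonlinear elliptic case. In the periodic linear case the optimal rate is $\ve$ \cite{GTY}.

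We borrow several ideas. Martingale bounds for the fluctuations were used by Kesten \cite{K} in first passage percolation. They were combined with approximate additivity for Hamilton--Jacobi equations in \cite{ACS,AC,DSZ}, where the increments are controlled by a priori estimates. Large-scale regularity by compactness goes back to Avellaneda and Lin \cite{AvL}, and to \cite{AS2} in the random setting. Section \ref{sec3} is a uniform version of the obstacle method of \cite{CSW,L}. Condition \eqref{approx} below is a variant of the $\delta$-solutions of \cite{CS,Tu}. Explicit rates for approximations of Bellman equations were obtained by different methods in \cite{Kr2,BJ}.

\medskip
\noindent\textbf{Outline of the Paper.} Section \ref{sec2} collects standard facts, and Section \ref{sec3} constructs $\Fb$. Sections \ref{sec4}, \ref{sec5} and \ref{sec6} prove the bound in Theorem \ref{corr}, Theorem \ref{main}, and the lower bounds, respectively. The appendices contain the deterministic estimates behind cases (ii) and (iii).

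\section{Preliminaries}\label{sec2}
\subsection{Notation}
We write $z=(x,t)$, $Q_{r}(z)=B_{r}(x)\times(t-r^{2},t]$ and $Q_r=Q_r(0)$. H\"older spaces refer to the metric $d(z,z')=(|x-x'|^{2}+|t-t'|)^{1/2}$, and $[w]_{V}$ is the Lipschitz seminorm on $V$ in this metric. The norm $|M|$ of $M\in\mathbb S^d$ is the sum of the absolute values of its eigenvalues. Constants which depend only on $d,\lambda,\Lambda$ are called universal. In Sections \ref{sec2}--\ref{sec4}, the constants $C,c,k$ are universal and may change from line to line.

The letter $H$ denotes a function on $\mathbb S^{d}$ satisfying (F3). Put $P_M(x)=\frac12x\cdot Mx$. A \emph{paraboloid} is a function $P=P_M+a(x)+\kappa t$ with $a$ affine. It is \emph{caloric} for $H$ if $\kappa=H(M)$. The classes $\underline S(f)$ and $\overline S(f)$ consist of the viscosity solutions of $w_{t}-\MM^{+}(D^{2}w)\leq f$ and $w_{t}-\MM^{-}(D^{2}w)\geq f$, respectively, and $S(0)=\underline S(0)\cap\overline S(0)$.

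For $M\in\mathbb S^d$ and $\kappa=1+\Lambda|M|$, the operator
\begin{equation}\label{FM}
F^{M}(N,y,s)=\kappa^{-1}F(M+\kappa N,y,s)
\end{equation}
again satisfies (F1)--(F4). So universal estimates at $M=0$ transfer to every $M$.

\subsection{Parabolic Regularity}
If $v_{t}-F(D^{2}v,\cdot)\leq f_{1}$ and $w_{t}-F(D^{2}w,\cdot)\geq f_{2}$ for constants $f_1,f_2$, then $v-w\in\underline S(f_{1}-f_{2})$. Indeed, for a test function $\phi$ violating this, $w+\phi$ would be a local supersolution contradicting (F4). We use this fact without comment, together with the following results from \cite{W,IS,Kr1}.
\begin{enumerate}[(R1)]
\item (ABP) Let $w\in\overline S(-f)$ in $Q_1$, with $f\geq0$ and $w\geq0$ on $\partial_pQ_1$. Then $\sup w^{-}\leq C\|f\|_{L^{d+1}(\mathcal C)}$. The contact set $\mathcal C$ consists of the points $(x,t)$ where an affine function of $x$ touches $w$ from below in $Q_1\cap\{s\leq t\}$.
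\item (Krylov--Safonov) Bounded functions in $\underline S(1)\cap\overline S(-1)$ satisfy interior H\"older estimates. These hold up to the boundary for Lipschitz data under an exterior cone condition. If $w\in S(0)$, then $\sup_{Q_{1/2}}|w|\leq C\|w\|_{L^{2}(Q_{1})}$.
\item There is a universal $\alpha_0\in(0,1)$ such that, if $H(0)=0$ and $u_{t}=H(D^{2}u)$ in $Q_{1}$, then $\|u\|_{C^{1,\alpha_{0}}(Q_{1/2})}\leq C\|u\|_{L^{\infty}(Q_{1})}$. Moreover $u_{x_{i}}\in S(0)$. If $H$ is convex or concave, or if $d=1$, the estimate holds in $C^{2,\alpha_{0}}$.
\end{enumerate}

\begin{lemma}\label{bar}
\begin{enumerate}[(a)]
\item If $w\in\underline S(0)$ in $Q_{r}$ and $w\leq\kappa t$ on $\partial_pQ_r$, with $\kappa\geq0$, then $w(0)\leq-c\kappa r^{2}$.
\item If $w\in\underline S(0)$ in $B_{R}\times(0,t_{0}]$, $w\leq A$ with $A\geq 0$, and $w(\cdot,0)\leq0$, then $w(0,t_{0})\leq CAt_{0}/R^{2}$.
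\item If $w\in S(0)$ in $Q_{r}$, then $\osc_{Q_{r}}w\leq C\sup_{t}\osc_{B_{r}}w(\cdot,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\psi=|x|^{2}+2d\Lambda t$ solves $\psi_t=\MM^+(D^2\psi)$. For (a), compare $w$ with $\kappa(\psi-r^{2})/(1+2d\Lambda)$. For (b), compare it with $A\psi/R^{2}$. For (c), let $A$ exceed the spatial oscillation. The maximum of $\pm w-A\psi/r^{2}$ over $\overline B_r\times[t_{1},t_{2}]$ is not attained on the lateral boundary, because the value on the axis is larger. It is therefore attained at time $t_{1}$.
\end{proof}

For bounded uniformly continuous $\varphi$, let $\mathcal T_{s,t}\varphi$ be the value at time $t$ of the bounded solution of $w_t=F(D^2w,x,t)$ in $\RR^d\times(s,t]$ with $w(\cdot,s)=\varphi$. It exists by Perron's method and is unique by Lemma \ref{bar}(b). By stability, it is a measurable function of $\varphi$ and of the restriction of $F$ to the times $[s,t]$. We set
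\[
W(\cdot,t)=\mathcal T_{0,t}0,\qquad\text{so that}\qquad |W(x,t)|\leq t.
\]

\subsection{Properties of the Obstacle Problem}
Let $K_{n}=(-2^{n-1},2^{n-1})^{d}\times(0,4^{n}]$, let $K$ be a translate of $K_n$, and let $|\ell|\leq3$. Denote by $w^{\ell}$ the solution of $w_{t}-F(D^{2}w,x,t)=\ell$ in $K$ which vanishes on $\partial_pK$. Let $\overline v$ be the least nonnegative supersolution of this equation, and $\underline v$ the greatest nonpositive subsolution. Put
\[
\overline m(K,\ell)=|\{\overline v=0\}|/|K|,\qquad \underline m(K,\ell)=|\{\underline v=0\}|/|K|.
\]
We recall the following from \cite{CSW} and \cite[Theorem 2.1]{L}. The function $\overline v$ is continuous, vanishes on $\partial_pK$, increases with the domain, and satisfies
\[
\ell\leq\overline v_{t}-F(D^{2}\overline v,x,t)\leq\ell+C\mathbf 1_{\{\overline v=0\}}.
\]
The symmetric statements hold for $\underline v$. Hence $\overline m(K,\ell)$ is at most the average of $\overline m(\cdot,\ell)$ over any partition of $K$ into congruent subcubes, and likewise for $\underline m$. Also $\underline v\leq w^{\ell}\leq\overline v$, and (R1) gives
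\begin{equation}\label{abp}
-C4^{n}\,\overline m(K,\ell)^{1/(d+1)}\leq w^{\ell}\leq C4^{n}\,\underline m(K,\ell)^{1/(d+1)}.
\end{equation}
Finally, $\overline m=1$ if $\ell<-1$, and $\overline m=0$ if $\ell>1$.

\section{The Construction of $\Fb$}\label{sec3}
To start the iteration we need qualitative homogenization with constants that do not depend on the law of $F$. For $n\geq m\geq0$, the cube $K_{n}$ splits into translates of $K_{m}$, arranged in $4^{n-m}$ time layers. By (F2), the even layers are independent of each other, and so are the odd ones.

\begin{lemma}\label{dich}
For $0<\eta<\frac12$ there is $N=N(\eta,d,\lambda,\Lambda)$ such that, whenever $|\ell|\leq2$,
\[
\EE\,\overline m(K_{N},\ell)\leq\eta\qquad\text{or}\qquad\EE\,\underline m(K_{N},\ell-\eta)\leq\eta.
\]
\end{lemma}
\begin{proof}
Let $N=p(j+q)$, where the integers $j,q,p$ are chosen large in this order. The numbers $a_{n}=\EE\,\overline m(K_{n},\ell)\in[0,1]$ are nonincreasing. Suppose that $a_{N}>\eta$. There is $n\leq N-j-q$ with $a_{n}-a_{n+j+q}\leq1/p$. Split $K=K_{n+j+q}$ into $J=2^{j(d+2)}$ translates $K'$ of $K_{n+q}$. Let $\overline v$ solve the obstacle problem in $K$, and let $\rho(K')$ be the density of $\{\overline v=0\}$ in $K'$. Let $A(K')$ be the average of $\overline m(\cdot,\ell)$ over the translates of $K_{n}$ which tile $K'$. Then
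\[
\rho(K')\leq A(K'),\qquad\sum_{K'}\EE[A(K')-\rho(K')]\leq J/p,\qquad\EE A(K')>\eta,\qquad\operatorname{Var}A(K')\leq3\cdot4^{-q}.
\]
By the inequalities of Markov and Chebyshev, the probability that $\rho(K')=0$ for some $K'$ is at most $J(2/(p\eta)+12\cdot4^{-q}\eta^{-2})\leq\eta/2$.

Outside this event, $\overline v$ vanishes somewhere in each $K'$. With $R=2^{n+j+q}$, (R2) gives $w^{\ell}\leq\overline v\leq C2^{-cj}R^{2}$. Let $\psi=t\prod_{i}(\frac14-x_{i}^{2})$ on $K_0$. By comparison,
\[
w^{\ell-\eta}\leq w^{\ell}-c\eta R^{2}\psi(x/R,t/R^{2}).
\]
If $j$ is large, the right side is negative outside a fraction $\eta/2$ of $K$. The contact set for the lower obstacle problem at level $\ell-\eta$ lies in this fraction. Thus $\EE\,\underline m(K_{N},\ell-\eta)\leq\EE\,\underline m(K,\ell-\eta)\leq\eta$.
\end{proof}

\begin{proposition}\label{ld}
The limit $\Fb(0)=\lim_{t\to\infty}\EE W(0,t)/t$ exists. For each $\eta>0$ there is $C_{\eta}=C(\eta,d,\lambda,\Lambda)$ such that
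\[
\PP\left[|W(0,t)-t\Fb(0)|>\eta t+C_{\eta}\mu\right]\leq e^{-\mu}\qquad\text{for all }t>0,\ \mu\geq1.
\]
\end{proposition}
\begin{proof}
Fix $\eta<\frac12$, and let $\ell$ be the least element of $\eta\mathbb Z\cap[-3,3]$ with $\EE\,\overline m(K_{N},\ell)\leq\eta$. Lemma \ref{dich}, applied at $\ell-\eta$, gives $\EE\,\underline m(K_{N},\ell-2\eta)\leq\eta$. Let $n>N$. Subadditivity and Hoeffding's inequality, applied to the even and to the odd layers, show that
\[
\overline m(K_{n},\ell)\leq2\eta\quad\text{and}\quad\underline m(K_{n},\ell-2\eta)\leq2\eta
\]
with probability at least $1-4\exp(-c\eta^{2}4^{n-N})$. Since $|w^{\ell}-w^{\ell-2\eta}|\leq2\eta4^{n}$, \eqref{abp} then gives $|w^{\ell}|\leq C\delta^{2}4^{n}$ in $K_n$, where $\delta=\eta^{1/(2d+2)}$.

The functions $W+\ell t$ and $w^{\ell}$ solve the same equation, and both are bounded by $Ct$. By Lemma \ref{bar}(b), they differ by at most $Ct^{2}4^{-n}$ at $(0,t)$ if $t\leq 4^n$. Choose $n$ with $t/\delta\leq4^{n}<4t/\delta$. We obtain
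\[
\PP\left[|W(0,t)+\ell t|>C\delta t\right]\leq4e^{-c_{\eta}t}\qquad\text{for }t\geq t_{\eta}.
\]
As $\eta$ is arbitrary, $\Fb(0)$ exists and $|\Fb(0)+\ell|\leq C\delta$. After renaming $\eta$, this proves the estimate for $t\geq C_\eta\mu/2$. For smaller $t$ it follows from $|W-t\Fb(0)|\leq2t$.
\end{proof}

Let $W_M$ be defined like $W$, with $F(M+\cdot)$ in place of $F$. By \eqref{FM}, $\Fb(M)=\lim\EE W_{M}(0,t)/t$ exists. Comparison gives $t\MM^{-}(M-N)\leq W_{M}-W_{N}\leq t\MM^{+}(M-N)$, so $\Fb$ satisfies (F3). If $F$ is convex in $M$, then so are $W_{M}$ and $\Fb$, since convex combinations of supersolutions are then supersolutions. Theorem \ref{corr} will show that $\Fb$ is the effective operator of \cite{L}.

\section{A Rate of Decay on the Approximate Correctors}\label{sec4}
Let $\chi_{M}(\cdot\,;s)$ solve $\chi_{t}-F(M+D^{2}\chi,x,t)=-\Fb(M)$ in $\RR^d\times(s,\infty)$ with zero data at time $s$. Then $P_{M}+t\Fb(M)+\chi_{M}$ solves the unscaled equation. For $Q=Q_{R}(x,t)$, define
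\[
\mathcal E(M,Q)=\frac{\sup_{Q}|\chi_{M}(\cdot\,;t-R^{2})|}{(1+|M|)R^{2}}.
\]
For $0\leq b\leq\frac12$, let $(\mathrm H_{b})$ be the statement that there is $k=k(b,d,\lambda,\Lambda)$ such that every $F$ satisfying (F1)--(F4) obeys
\[
\PP\left[|W(0,t)-t\Fb(0)|>\mu^{k}t^{1-b}\right]\leq e^{-\mu}\qquad\text{for all }t\geq1,\ \mu\geq2+\ln t.
\]
The statement $(\mathrm H_{0})$ is trivial, and our goal is $(\mathrm H_{1/2})$. Since $\mu\geq2$, constants can be absorbed into powers of $\mu$.

\begin{lemma}\label{unif}
Assume $(\mathrm H_{b})$ and let $\eta>0$. There is $k=k(b,\eta,d,\lambda,\Lambda)$ such that, for $\tau\geq2$ and $\mu\geq2+\ln\tau$, with probability at least $1-e^{-\mu}$,
\[
\mathcal E(M,Q_{R}(x,t))\leq\min\{\mu^{k}R^{-2b},\ \eta+\mu^{k}R^{-2}\}
\]
for all $|M|\leq\tau^{2}$, $|x|\leq\tau$, $|t|\leq\tau$ and $1\leq R^{2}\leq\tau$.
\end{lemma}
\begin{proof}
By comparison, $\chi_{M}(x,t;s)$ is Lipschitz in $M$ and $s$. By (R2), it is H\"older in $(x,t)$. On the range in question, the constants are at most $\tau^{C}$. So its values are determined, up to an error $1$, by its values on a net of at most $\tau^{C}$ points. At each point of the net, apply $(\mathrm H_{b})$ and Proposition \ref{ld} to a translate of $F^{M}$, with $C\mu$ in place of $\mu$. A union bound finishes the proof.
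\end{proof}

\subsection{The Increments of $W$}
\begin{lemma}\label{flat}
There are universal $\alpha,\theta,\eta_{0}\in(0,1)$ with the following property. Let $H(0)=0$, and let $v$ be continuous with $|v|\leq1$ in $Q_{1}$. Suppose that for each $|M|\leq1/\eta_{0}$ there is a function $\zeta_{M}$ with $|\zeta_{M}|\leq\eta_{0}$ and $v-P_{M}-tH(M)-\zeta_{M}\in S(0)$. Then $\sup_{Q_{\theta}}|v-a|\leq\theta^{1+\alpha}$ for some affine function $a(x)$.
\end{lemma}
\begin{proof}
Let $\alpha=\alpha_{0}/2$. By (R3), we may fix $\theta$ so that the conclusion holds with $\frac12\theta^{1+\alpha}$ for all solutions of $v_t=H(D^2v)$ bounded by $1$. Suppose that $v_{n},H_{n}$ violate the lemma with $\eta_{0}=1/n$. The hypothesis for $M=0$ and (R2) show that, along a subsequence, $v_{n}\to v$ locally uniformly in $Q_1$. We may also assume $H_{n}\to H$. By stability, $v-P_{M}-tH(M)\in S(0)$ for every $M$. If $\phi$ touches $v$ from one side, take $M$ to be the Hessian of $\phi$ at the touching point. This shows that $v_{t}=H(D^{2}v)$, which contradicts the choice of $\theta$.
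\end{proof}

For $\tau\geq2$, set
\[
\Delta=1+\sup\{|W(x,t)-W(x,t')|:\ |x|\leq\tau,\ 0\leq t'\leq t\leq\tau,\ t-t'\leq2\}.
\]
\begin{lemma}\label{incr}
Assume $(\mathrm H_{b})$ and let $b'=\min\{\frac12,b+\frac\alpha2\}$. Then $\PP[\Delta>\mu^{k}\tau^{1/2-b'}]\leq e^{-\mu}$ for $\mu\geq2+\ln\tau$.
\end{lemma}
\begin{proof}
Since $\Delta\leq3\tau$, we may assume that $\tau$ is large. We work on the event of Lemma \ref{unif} with $\eta=\eta_{0}^{2}/4$. There is a power $R_{*}\geq2/\theta$ of $\mu$ such that, for $R\geq R_{*}$, the bound in that lemma is at most
\[
\delta(R)=\min\{\eta_{0}^{2}/2,\ \mu^{k}R^{-2b}\}.
\]
Fix $z=(x,t)$ with $|x|,t\leq\tau$. We may assume $t\geq R_{*}^{2}$, because $|W|\leq t$. Put $R_{j}=\theta^{j}\sqrt t$ and $\widetilde W(y,s)=W(y,s)-s\Fb(0)$. Let $e_{j}\leq2\tau$ be the distance in $L^{\infty}(Q_{R_{j}}(z))$ from $\widetilde W$ to the affine functions of $y$, and let $a_j$ attain it. Since $\widetilde W=\chi_{0}(\cdot\,;0)$, we have $e_{0}\leq\delta(R_{0})R_{0}^{2}$.

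Suppose that $R_{j}\geq R_{*}$, and put $h=e_{j}R_{j}^{-2}+2\delta(R_{j})/\eta_{0}$. Apply Lemma \ref{flat} to the rescaling of $(\widetilde W-a_{j})/(hR_{j}^{2})$ from $Q_{R_j}(z)$ to $Q_1$. We take $H(M)=(\Fb(hM)-\Fb(0))/h$, and $\zeta_{M}$ is the rescaling of $\chi_{hM}(\cdot\,;t-R_j^2)/(hR_{j}^{2})$. The hypothesis holds, because $h/\eta_0\leq\tau^{2}$ and
\[
|\zeta_{M}|\leq\delta(R_{j})\left(\frac1h+\frac1{\eta_{0}}\right)\leq\eta_{0}.
\]
Hence $e_{j+1}\leq\theta^{1+\alpha}(e_{j}+C\delta(R_{j})R_{j}^{2})$. Let $J$ be the first index with $R_{J}<R_{*}$. Then $J\leq C\mu$, and
\[
\frac{e_{J}}{R_{J}^{1+\alpha}}\leq C\mu^{k}\sum_{j<J}R_{j}^{1-\alpha-2b}\leq C\mu^{k+1}\tau^{1/2-b'}.
\]
Since $R_{J}\geq2$ and affine functions do not depend on time, $|W(x,t)-W(x,t')|\leq2e_{J}+2$ for $0\leq t-t'\leq2$.
\end{proof}

\subsection{Decay Estimate}
\begin{proposition}\label{boot}
$(\mathrm H_{b})$ implies $(\mathrm H_{b'})$. Consequently, $(\mathrm H_{1/2})$ holds.
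\end{proposition}
\begin{proof}
Let $\tau\geq2$, $p\geq2$, $L=2+\ln\tau$ and $m(\tau)=\EE W(0,\tau)$. Lemma \ref{incr} with $\mu=pL$ and the bound $\Delta\leq3\tau$ give $\|\Delta\|_{L^{p}(\PP)}\leq(pL)^{k}\tau^{1/2-b'}$.

\emph{Fluctuations.} Let $\EE_{j}$ be the conditional expectation given the restriction of $F$ to $\{s\leq j\}$. Put $Y=W(0,\tau)$. Then $\EE_{-1}Y=m(\tau)$ and $\EE_{\lceil\tau\rceil}Y=Y$. For $0\leq j\leq\lceil\tau\rceil$, set
\[
j_{-}=\max\{j-1,0\},\qquad j_{+}=\min\{j+1,\tau\},\qquad Y_{j}=\big(\mathcal T_{j_{+},\tau}W(\cdot,j_{-})\big)(0).
\]
The variable $Y_{j}$ is a function of the medium before time $j-1$ and the medium after time $j+1$. By (F2), $\EE_{j}Y_{j}=\EE_{j-1}Y_{j}$. On the other hand, $Y=(\mathcal T_{j_{+},\tau}W(\cdot,j_{+}))(0)$. The two solutions are bounded by $\tau$, and their initial data differ by at most $\Delta$ in $B_{\tau}$. Lemma \ref{bar}(b) with $R=\tau$ gives $|Y-Y_{j}|\leq C\Delta$. Therefore
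\[
\|(\EE_{j}-\EE_{j-1})Y\|_{L^p}=\|(\EE_{j}-\EE_{j-1})(Y-Y_{j})\|_{L^p}\leq C\|\Delta\|_{L^p}.
\]
Burkholder's inequality yields
\begin{equation}\label{fluct}
\|W(0,\tau)-m(\tau)\|_{L^{p}}\leq Cp\sqrt\tau\,\|\Delta\|_{L^p}\leq(pL)^{k}\tau^{1-b'}.
\end{equation}

\emph{Bias.} Let $X=\sup_{B_{\tau}}|W(\cdot,\tau)-m(\tau)|$. By (R2), this supremum may be taken over $\tau^{C}$ points, up to an error $1$. Stationarity and \eqref{fluct} with $p=L$ then give $\EE X\leq L^{k}\tau^{1-b'}$. By Lemma \ref{bar}(b),
\[
|W(0,2\tau)-m(\tau)-(\mathcal T_{\tau,2\tau}0)(0)|\leq X+C.
\]
Taking expectations, $|m(2\tau)-2m(\tau)|\leq L^{k}\tau^{1-b'}$. We divide by $2\tau$ and sum over $\tau,2\tau,4\tau,\dots$. Since $b'\geq\alpha/2$, this gives $|m(\tau)-\tau\Fb(0)|\leq L^{k}\tau^{1-b'}$.

Together with \eqref{fluct} for $p=\mu$ and Chebyshev's inequality, this proves $(\mathrm H_{b'})$. Starting from $(\mathrm H_0)$, we reach $(\mathrm H_{1/2})$ in $\lceil1/\alpha\rceil$ steps.
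\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{corr}]
By \eqref{FM}, we may take $M=0$. The difference of $w_{\ve}$ and $\ve^{2}\chi_{0}(x/\ve,t/\ve^{2};-\ve^{-2})$ belongs to $S(0)$. Hence $\|w_{\ve}\|_{L^\infty(Q_1)}\leq2\mathcal E(0,Q_{1/\ve})$, and we apply Lemma \ref{unif} with $b=\frac12$.
\end{proof}

\section{The Proof of Theorem \ref{main}}\label{sec5}
Constants may now depend on the data listed in the theorem. We work on the event of Lemma \ref{unif} with $b=\frac12$, $\tau=C\ve^{-2}$, and $C\mu$ in place of $\mu$. We bound $u^{\ve}-u$ from above. The lower bound follows by passing to $-u^\ve$ and $-F(-M,y,s)$.

\begin{lemma}\label{test}
Let $\ve\leq r\leq1$ and $Q_{r}(z)\subset D_{T}$. Suppose that $u^{\ve}-\phi$ attains its maximum over $\overline Q_{r}(z)$ at $z$. Then every paraboloid $P$ satisfies
\[
P_{t}-\Fb(D^{2}P)\leq C\left(r^{-2}\|\phi-P\|_{L^{\infty}(Q_{r}(z))}+\mu^{k}\frac{\ve}{r}(1+|D^{2}P|)\right).
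\]
\end{lemma}
\begin{proof}
Translate so that $z=0$. Put $M=D^{2}P$, $\kappa=P_{t}-\Fb(M)$ and $A=\|\phi-P\|_{L^\infty(Q_r)}$. We may assume $\kappa>0$.

Suppose that $|M|\leq\ve^{-4}$. The rescaled corrector $\chi^{\ve}$ for $M$ on this cylinder satisfies $|\chi^{\ve}|\leq A':=\mu^{k}\ve r(1+|M|)$. The function $w=u^{\ve}-(P-\kappa t)-\chi^{\ve}$ belongs to $S(0)$, and $w-w(0)\leq\kappa t+2A+2A'$. By Lemma \ref{bar}(a), $c\kappa r^{2}\leq2A+2A'$.

Suppose that $|M|>\ve^{-4}$. As $u^\ve$ is bounded, $P-P(0)\geq-2A-C$ in $Q_{r}$. So $P_t$ and the eigenvalues of $-M$ are at most $C(A+1)r^{-2}$, and hence so is $\kappa$. Finally, $r^{-2}\leq\ve|M|/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $r=\ve^{1/(1+\gamma)}$ and $\kappa>0$. Let $z=(x,t)$ maximize $u^{\ve}-u-\kappa t$ over $\overline{D_{T}}$. If $Q_{r}(z)\subset D_{T}$, apply Lemma \ref{test} to $\phi=u+\kappa t$ and its Taylor paraboloid at $z$. This gives $\kappa\leq C(r^{\gamma}+\mu^{k}\ve/r)$. Take $\kappa$ to be twice this bound. Then $\dist(x,\partial D)<r$ or $t<r^{2}$. The function $u^{\ve}-u$ belongs to $\underline S(C)$ and vanishes on $\partial_{p}D_{T}$. The usual barriers at an exterior ball and at $t=0$ give $(u^{\ve}-u)(z)\leq Cr$. Thus $u^{\ve}-u\leq Cr+\kappa T\leq C\mu^{k}\ve^{\gamma/(1+\gamma)}$.

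For (ii) and (iii), let $r=(\mu^{k}\ve)^{1/2}$. We may assume that $r$ is small, since otherwise \eqref{rate} is trivial. By Lemma \ref{test}, $v=u^{\ve}$ has the following property, with $H=\Fb$ and $K=C$:
\begin{equation}\label{approx}
\begin{gathered}
\text{if $Q_r(z)$ lies in the domain and $v-\phi$ attains its maximum over $\overline Q_r(z)$ at $z$, then}\\
P_{t}-H(D^{2}P)\leq K\left(r^{-2}\|\phi-P\|_{L^{\infty}(Q_{r}(z))}+r(1+|D^{2}P|)\right)\quad\text{for all paraboloids $P$.}
\end{gathered}
\end{equation}

(ii) Proposition \ref{convex} gives $u^{\ve}-u\leq Cr^{2\beta}$.

(iii) Let $c_{0}$ be the exponent in Proposition \ref{general}, and put $\sigma=r^{c_{0}/(3+c_{0})}$. Let $z$ maximize $u^{\ve}-u-\kappa t$. If $Q_{\sigma}(z)\subset D_{T}$, dilate this cylinder to $Q_{1}$ without changing the values of the functions. Then \eqref{approx} holds at scale $r/\sigma$ for the operator $\sigma^{2}\Fb(\sigma^{-2}\,\cdot)$. Proposition \ref{general} gives $\sigma^{2}\kappa\leq C(r/\sigma)^{c_{0}}=C\sigma^{3}$. Take $\kappa=2C\sigma$. Then $z$ is within distance $\sigma$ of $\partial_pD_T$, where $u^{\ve}-u\leq C\sigma^{c}$ by (R2). Thus $u^\ve-u\leq C\sigma^c+\kappa T$.
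\end{proof}

\section{The Optimality of the Exponents}\label{sec6}
In this section $C$ and $c$ depend at most on $d$.

\subsection{The Noise}
Take a Poisson process of intensity one on $\RR$, and delete each point which has a neighbor within distance $\frac14$. Give the remaining points $s_{j}$ independent uniform phases $\theta_{j}$. Fix a smooth nonzero function $0\leq\varphi\leq1$ supported in $(-\frac18,\frac18)$. For a small constant $\vartheta$ chosen below, set
\[
Z(s)=\vartheta\sum_{j}e^{i\theta_{j}}\varphi(s-s_{j}).
\]
This process is stationary, uniformly Lipschitz, bounded by $\vartheta$, and has range of dependence less than $1$. Its law is invariant under multiplication by unit complex numbers. Its covariance $\EE[Z(s)\overline{Z(s')}]$ is nonnegative and not identically zero.

\begin{proof}[Proof of the lower bound in Theorem \ref{corr}]
Let $F=\tr M+\re Z(s)$, so that $\Fb(M)=\tr M$. The function $w_{\ve}-\ve^{2}\int_{0}^{t/\ve^{2}}\re Z\,ds$ solves the heat equation. By Lemma \ref{bar}(c), $\ve^{2}|\int_{-\ve^{-2}}^{0}\re Z\,ds|\leq C\|w_{\ve}\|_{L^\infty(Q_1)}$. By the central limit theorem, the left side has mean at least $c\vartheta\ve$ for small $\ve$.
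\end{proof}

\subsection{A Problem on the Torus}
Let $L\geq2$ and $G(\xi,N)=\cos(\xi_{2}+N_{22})\sin N_{11}$. On $\mathbb T^{2}=(\RR/2\pi\mathbb Z)^{2}$, consider
\begin{equation}\label{torus}
V_{\tau}-\Delta V=L\re\big(Z(L^{2}\tau)e^{i\xi_{1}}\big)+\kappa G(\xi,D^{2}V)+\kappa|V_{12}|,\qquad V(\cdot,0)=0.
\end{equation}
Subscripts on functions denote derivatives in $\xi$.

\begin{lemma}\label{drift}
There is a choice of $\vartheta$ such that, for all small $\kappa>0$ and all $L\geq2$, \eqref{torus} has a classical solution with
\[
|V_{22}|\leq C\kappa L,\qquad\osc_{\mathbb T^2}V(\cdot,\tau)\leq CL,\qquad\EE\fint_{\mathbb T^{2}}V(\xi,\tau_{1})\,d\xi\geq c\kappa^{2}\tau_{1}\quad\text{for }\tau_{1}\geq4.
\]
\end{lemma}
\begin{proof}
For $\kappa=0$ the solution is $A=\re(X(\tau)e^{i\xi_{1}})$, where
\[
X(\tau)=\int_{0}^{\tau}e^{-(\tau-\tau')}LZ(L^{2}\tau')\,d\tau',\qquad |X|+|X'|\leq3L.
\]
Let $\langle\cdot\rangle$ denote the expectation of the average over $\mathbb T^{2}\times(0,\tau_{1})$, and let $\|\cdot\|$ be the associated $L^{2}$ norm, with the Frobenius norm on matrices. If $B_{\tau}-\Delta B=\phi$ and $B(\cdot,0)=0$, the energy estimate gives
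\begin{equation}\label{energy}
\|D^{2}B\|\leq\|\phi\|,
\end{equation}
and this also holds for each realization. The function $G$ is bounded by $1$, is $2$-Lipschitz in $N$, and vanishes at $N=0$. So the Picard iteration for $V-A$ is a contraction when $\kappa$ is small. By the Schauder estimates, the $C^{0,1/2}$ seminorms of the Hessians of the iterates stay below $C\kappa L$. These Hessians have zero mean on $\mathbb T^2$. We obtain a unique classical solution with $|D^{2}(V-A)|\leq C\kappa L$, which gives the first two bounds.

Let $V^{0}$ solve \eqref{torus} without its last term. Replacing $Z$ by $-Z$ replaces $V^{0}(\xi_{1},\xi_{2},\tau)$ by $-V^{0}(\xi_{1},-\xi_{2},\tau)$. Hence $\langle G(\xi,D^{2}V^{0})\rangle=0$. Let $B$ solve
\[
B_{\tau}-\Delta B=G(\xi,D^{2}A)=-\cos\xi_{2}\sin A,\qquad B(\cdot,0)=0.
\]
Using \eqref{energy} three times, together with $A_{12}=0$, we find for $\kappa\leq\frac16$ that
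\[
\|D^{2}(V^{0}-A)\|\leq\kappa,\qquad\|D^{2}(V^{0}-A-\kappa B)\|\leq2\kappa^{2},\qquad\|D^{2}(V-V^{0})\|\leq2\kappa^{2}.
\]
Averaging \eqref{torus} now gives
\begin{equation}\label{speed}
\frac1{\tau_{1}}\EE\fint_{\mathbb T^{2}}V(\xi,\tau_{1})\,d\xi=\kappa\langle G(\xi,D^{2}V)\rangle+\kappa\langle|V_{12}|\rangle\geq\kappa^{2}\langle|B_{12}|\rangle-8\kappa^{3}.
\end{equation}

It remains to bound $\langle|B_{12}|\rangle$ from below. Let $Y(\tau)=\fint Be^{-i\xi_{1}}\cos\xi_{2}\,d\xi$. Integration by parts gives $|Y|\leq\fint|B_{12}|\,d\xi$. Also $Y'+2Y=-\frac14X+O(|X|^{2})$ and $\EE|X|^{2}\leq C\vartheta^{2}$. So $\EE|Y-Y_{0}|\leq C\vartheta^{2}$, where
\[
Y_{0}(\tau)=-\frac14\int_{0}^{\tau}\big(e^{-(\tau-\tau')}-e^{-2(\tau-\tau')}\big)LZ(L^{2}\tau')\,d\tau'.
\]
The kernel and the covariance of $Z$ are nonnegative, so $\EE|Y_{0}|^{2}\geq c\vartheta^{2}$ for $\tau\geq2$. The finite range of dependence gives $\EE|Y_{0}|^{4}\leq C\vartheta^{4}$. By H\"older's inequality, $\EE|Y_{0}|\geq c\vartheta$. We fix $\vartheta$ small and obtain $\langle|B_{12}|\rangle\geq c$. The lemma follows from \eqref{speed}.
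\end{proof}

\subsection{The Proof of Theorem \ref{sharp}}
Fix $\zeta\in C_{c}^{\infty}((1,2))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[\frac54,\frac74]$. Let $Z_{n}$, $n\geq1$, be independent copies of $Z$. For numbers $L_{n}\geq2$ to be chosen, put
\[
a_{n}=\kappa2^{-n},\qquad h_{n}=a_{n}/L_{n},\qquad\ve_{n}=h_{n}/L_{n},\qquad\text{so that}\qquad h_{n}=(a_{n}\ve_{n})^{1/2}.
\]
Define
\[
F(M,y,s)=\tr M+\kappa|M_{12}|+\sum_{n\geq1}\zeta(2^{n}M_{22})\left[a_{n}\re\big(Z_{n}(s)e^{iy_{1}/L_{n}}\big)+\kappa h_{n}\cos\frac{M_{22}}{h_{n}}\sin\frac{M_{11}}{h_{n}}\right].
\]
The summands have disjoint supports in $M$. Thus $F-\tr M$ is $C\kappa$-Lipschitz in $M$ and uniformly Lipschitz in $(y,s)$. This gives (F3) and (F4) for small $\kappa$. The properties of $Z$ give (F1) and (F2).

Let $M=m\,e_{2}\otimes e_{2}$. Then $W_{M}-ms$ depends only on $(y_{1},s)$, and it changes sign when all the $Z_{n}$ do. So $\Fb(M)=m$. Since $D^{2}u=x_{2}\,e_{2}\otimes e_{2}$ and $u_{t}=x_{2}$, the polynomial $u$ solves \eqref{limit}.

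Fix $n$ and drop it from $a,h,L,\ve$. Let $V$ solve \eqref{torus} with $Z=Z_{n}$, and set
\[
U=u+h^{3}V(x_{1}/h,x_{2}/h,t/h^{2}).
\]
Put $\sigma=2^{-n-3}$ and $Q=B_{\sigma}(\frac32 2^{-n}e_{2})\times(0,\sigma^{2}]\subset D_{T}$. We have $U_{22}=x_{2}+hV_{22}$ and $|hV_{22}|\leq C\kappa^{2}2^{-n}$. Hence $2^{n}U_{22}\in[\frac54,\frac74]$ in $Q$ if $\kappa$ is small. Using $\ve L=h$ and $a=hL$, we see from \eqref{torus} that $U$ solves the equation in \eqref{hom} in $Q$.

Therefore $U-u^{\ve}\in S(0)$ in $Q$, and this difference vanishes at $t=0$. Its spatial oscillation is at most $Ch^{3}L+2\|u^{\ve}-u\|_{L^\infty}$. By Lemma \ref{bar}(c),
\[
h^{3}\fint_{\mathbb T^{2}}V(\xi,\sigma^{2}/h^{2})\,d\xi\leq Ch^{3}L+C\|u^{\ve}-u\|_{L^\infty(D_T)}.
\]
We take expectations and apply Lemma \ref{drift}. For large $L$ this gives
\[
\EE\|u^{\ve}-u\|_{L^\infty(D_T)}\geq c\kappa^{2}\sigma^{2}h-Cah^{2}\geq c_{n}\ve^{1/2},
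\]
where $c_{n}>0$ does not depend on any of the $L_j$. It remains to take $L_{n}$ so large that $f(\ve_{n})\leq c_{n}$. \qed

\appendix
\section{An Error Estimate for Convex Operators}
\begin{proposition}\label{convex}
Let $D$ satisfy a uniform exterior ball condition. Let $H$ be convex or concave, or let $d=1$, and suppose $|H(0)|\leq K$. Let $v\in\underline S(K)$ satisfy \eqref{approx} in $D_T$, let $u_{t}=H(D^{2}u)$ in $D_T$, and let $u=v=g$ on $\partial_pD_T$, with $[g]_{\partial_pD_T}\leq K$. For each $\gamma\in(0,1)$,
\[
v-u\leq Cr^{\gamma}\quad\text{in }D_T,\qquad C=C(d,\lambda,\Lambda,D_T,K,\gamma).
\]
\end{proposition}

Constants in this appendix may depend on these parameters. They do not depend on the number $\rho$ below unless written $C_\rho$.

\subsection{Two Barriers}
\begin{lemma}\label{bdry}
Let $\kappa\in(0,1)$, and let $V$ be $D_T$ or $B_1\times(0,1]$. Let $\sigma(x,t)$ be the minimum of $\sqrt t$ and the distance $\delta(x)$ to the lateral boundary. There is a continuous function $b$ with $c\sigma^{\kappa}\leq b\leq C\sigma^{\kappa}$ which, at each $z\in V$, is touched from above in $Q_{c\sigma(z)}(z)$ by a paraboloid $q$ with
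\[
q_{t}-\MM^{+}(D^{2}q)\geq c\sigma(z)^{\kappa-2},\qquad|q_{t}|+|D^{2}q|\leq C\sigma(z)^{\kappa-2}.
\]
Moreover, if $w\in\underline S(1)$, $[\varphi]_{V}\leq1$ and $w\leq\varphi$ on $\partial_{p}V$, then $w\leq\varphi+C\sigma^{\kappa}$ in $V$. The constants depend on $\kappa$.
\end{lemma}
\begin{proof}
Take $b=\min\{e^{At}\delta(x)^{\kappa},t^{\kappa/2}\}$ with $A$ large. Suppose that the first term is active at $z=(x_0,t_0)$. Let $B_{R}(y)$ be the exterior ball at a boundary point nearest to $x_0$, and put $\varrho=|x-y|-R$. Then $\tilde q=e^{At}\varrho^{\kappa}$ touches $b$ from above at $z$, and
\[
\tilde q_{t}-\MM^{+}(D^{2}\tilde q)\geq e^{At}\big(A\varrho^{\kappa}+\lambda\kappa(1-\kappa)\varrho^{\kappa-2}-C\varrho^{\kappa-1}\big)\geq c\varrho^{\kappa-2}.
\]
If the second term is active, take $\tilde q=t^{\kappa/2}$. In both cases, let $q$ be the Taylor paraboloid of $\tilde q$ plus a small multiple of $\sigma(z)^{\kappa-2}(|x-x_{0}|^{2}+t_{0}-t)$.

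For the last claim, mollify $\varphi$ at a scale proportional to $\sigma$. This gives $\tilde\varphi$ with $|\tilde\varphi-\varphi|\leq C\sigma$ and $|\tilde\varphi_{t}|+|D^{2}\tilde\varphi|\leq C/\sigma$. Compare $w$ with $\tilde\varphi+Cb$.
\end{proof}

The second barrier is bounded independently of $\rho$, yet it is a strict supersolution wherever $u$ has large third derivatives at scale $\rho$. As in the Evans--Krylov theorem, it uses that second differences of $u$ satisfy a differential inequality.

\begin{lemma}\label{gain}
Let $H$ be as in Proposition \ref{convex}, with $H(0)=0$. Let $u_{t}=H(D^{2}u)$ and $|u|\leq1$ in $Q_{1}$, and let $\rho>0$ be small. There is a function $\Psi$ on $\overline Q_{1/2}$, with $|\Psi|\leq C$ and $[\Psi]_{Q_{1/2}}\leq C_{\rho}$, which has the following property. For each $z\in Q_{1/4}$ there are $\Gamma\geq0$ and a caloric paraboloid $P$ such that
\[
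|D^{2}P|\leq C,\qquad[u-P]_{Q_{\rho}(z)}\leq C\rho^{2}\Gamma,
\]
and, for $0<\eta\leq\rho^{4}$, the function $\phi=u+\eta\Psi$ satisfies $\phi_{t}-H(D^{2}\phi)\geq\eta(\Gamma-C)$ in $Q_{\rho}(z)$.
\end{lemma}
\begin{proof}
Continue $u$ as a solution up to time $1$, with time-independent lateral data. By (R3), it is bounded in $C^{2,\alpha_0}$ in the interior. Define
\[
\Gamma=\rho^{-2}\min_{a}\Big(\fint_{Q_{8\rho}(z)}|Du-a|^{2}\Big)^{1/2},
\]
where $a$ ranges over the affine vector fields $a(x)$. The minimizer satisfies $|Da|\leq C$, because $Du$ is Lipschitz. The components of $Du-a$ lie in $S(0)$, so (R2) gives $|Du-a|\leq C\rho^{2}\Gamma$ in $Q_{4\rho}(z)$. Integrating around circles, we see that the antisymmetric part of $Da$ is at most $C\rho\Gamma$. So there is a caloric $P$ with $|D^2P|\leq C$ and $|D(u-P)|\leq C\rho^{2}\Gamma$ in $Q_{4\rho}(z)$. Lemma \ref{bar}(c), applied at all scales to $u-P$, gives the bound on $[u-P]_{Q_\rho(z)}$.

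Let $E=B_{10\rho}\times(-100\rho^{2},100\rho^{2})$. Note that $Q_{8\rho}(z)\subset z'+E$ for all $z'\in Q_{\rho}(z)$.

\emph{Convex or concave $H$.} Put $R=10d\rho$. For $(y,s)\in E$, define
\[
\nu u(x,t)=\frac12u(x+y,t+s)+\frac12\sum_{i,\pm}\Big(\frac1{2d}\mp\frac{y_{i}}{2R}\Big)u(x\pm Re_{i},t).
\]
This is an average of translates of $u$ whose spatial displacements have mean zero. Let $w=\pm\rho^{-2}(\nu u-u)$, with the plus sign if $H$ is convex and the minus sign otherwise. Then $|w|\leq A$ for a universal $A$, and $\rho|Dw|+\rho^{2}|D^{2}w|+\rho^2|w_t|\leq C$. Set
\[
\Psi=-\fint_{E}(A-w)^{2}\,dy\,ds.
\]
Fix $z'\in Q_{\rho}(z)$, and put $M=D^{2}u(z')$ and $N=\eta D^{2}\Psi(z')$. Then $|N|\leq C\rho^{2}$. Let $\mathsf L$ be a subgradient of $H$ at $M+N$ in the convex case, and a supergradient at $M$ in the concave case. Then $\mathsf L\geq\lambda I$, and for all $M'$,
\[
H(M+N)-H(M)\leq\mathsf L:N,\qquad\pm\big(H(M')-H(M)-\mathsf L:(M'-M)\big)\geq-C|N|.
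\]
The second inequality and the equation for $u$ give $w_{t}-\mathsf L:D^{2}w\geq-C$ at $z'$. The first then gives, at $z'$,
\[
\phi_{t}-H(D^{2}\phi)\geq\eta(\Psi_{t}-\mathsf L:D^{2}\Psi)\geq\eta\Big(2\lambda\fint_{E}|Dw|^{2}\,dy\,ds-C\Big).
\]
Now $\pm2\rho^{2}Dw(z')$ equals $Du(z'+(y,s))$ minus an affine function of $y$. So the last average is at least $c\Gamma^{2}$, and $c\Gamma^{2}\geq\Gamma-C$.

\emph{The case $d=1$.} For smooth $H$, the function $w=u_{xx}$ solves $w_{t}=(H'(w)w_{x})_{x}$. Caccioppoli's inequality bounds $u_{xxx}$ and $u_{xt}$ in $L^{2}_{\rm loc}$. By approximation, these bounds hold for every $H$. Let $\psi(z')=(\fint_{z'+E}u_{xxx}^{2}+u_{xt}^{2})^{1/2}$. Then $\|\psi\|_{L^{2}(Q_{2/3})}\leq C$ and $\psi\leq C_\rho$. By Poincar\'e's inequality, $\Gamma\leq C_{1}\psi$ in $Q_{\rho}(z)$. Let $\Psi$ solve $\Psi_{t}-\MM^{+}(\Psi_{xx})=C_{1}\psi$ in $Q_{2/3}$ with zero boundary data. It is bounded by (R1), since $d+1=2$, and Lipschitz in $Q_{1/2}$ by the interior gradient estimate \cite{W}.
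\end{proof}

\subsection{The Proof of Proposition \ref{convex}}
We may assume that $r$ is small. For $0<s\leq1$, define
\[
\NN(\phi,Q_{s}(z))=\inf_{P\text{ caloric}}\left\{s^{-1}[\phi-P]_{Q_{s}(z)}+s(1+|D^{2}P|)\right\}.
\]
Fix $K_{1}$ so large that $|q_{t}|+|D^{2}q|\leq K_{1}c\sigma^{\kappa-2}$ in Lemma \ref{bdry}, for $\kappa=\frac{1-\alpha_0}2$ and for $\kappa=\frac{1-\gamma}2$. We say that $\phi$ is a \emph{test function} in $Q_{s}(z)\subset D_{T}$ if $v-\phi$ attains its maximum over $\overline Q_{s}(z)$ at $z$. Consider two properties of $v$.
\begin{description}
\item[$I(s,\theta)$] If $w+q$ is a test function in $Q_s(z)$, where $w_{t}=H(D^{2}w)$ and $q$ is a paraboloid with $q_{t}-\MM^{+}(D^{2}q)\geq\ell$ and $|q_{t}|+|D^{2}q|\leq K_{1}\ell$, then $\ell\leq\theta\NN(w,Q_{s}(z))$.
\item[$J(s,\theta)$] If $\phi$ is a test function in $Q_s(z)$ with $\phi_{t}-H(D^{2}\phi)\geq\ell$, then $\ell\leq\theta\NN(\phi,Q_{s}(z))$.
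\end{description}

\smallskip
\noindent\emph{Step 1. $I(s,C(r/s)^{\alpha_{0}})$ holds for $2r\leq s\leq1$.}
Let $\NN=\NN(w,Q_s(z))$, and let $P$ be the Taylor paraboloid of $w$ at $z$. By (R3), $|w-P|\leq Cr^{2}(r/s)^{\alpha_{0}}\NN$ in $Q_{r}(z)$, and $s(1+|D^{2}P|)\leq C\NN$. Applying \eqref{approx} to $w+q$ and $P+q$ gives $\ell\leq C(r/s)^{\alpha_{0}}\NN+KK_{1}r\ell$. The last term is absorbed.

\smallskip
\noindent\emph{Step 2. Let $\beta\in\{\alpha_{0},\gamma\}$ and $B\geq1$. If $I(s,B(r/s)^{\beta})$ holds for all $2r\leq s\leq1$, then $J(s,CB(r/s)^{\beta})$ holds for the same $s$, and $v-u\leq CBr^{\beta}$ in $D_T$.}

Put $\beta'=\frac{1+\beta}2$. Let $\phi$ be as in $J$, normalized by $\phi(z)=v(z)$, and put $\NN=\NN(\phi,Q_s(z))$. Let $P$ nearly attain this infimum. Let $w$ solve $w_t=H(D^2w)$ in $Q_{s}(z)$ with boundary data $\phi$. Let $\sigma$ and $b$ be the functions of Lemma \ref{bdry} with $\kappa=\beta'-\beta$, transported from the unit cylinder to $Q_s(z)$ without changing their values. The last part of that lemma, with exponent $\beta'$ and applied to $\pm(w-P)$, gives $|w-\phi|\leq C\NN s^{2}\sigma^{\beta'}$. Since $v\leq\phi$, this and (R3) imply, at each point $z'$,
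\begin{equation}\label{layer}
(v-w)(z')\leq C\NN s^{2}\sigma(z')^{\beta'},\qquad\NN\big(w,Q_{cs\sigma(z')}(z')\big)\leq C\NN\sigma(z')^{\beta'-2}.
\end{equation}
Let $z'$ maximize $v-w-\eta s^{2}b$, and write $\sigma=\sigma(z')$. If $cs\sigma\geq2r$, property $I$ at scale $cs\sigma$ gives
\[
c\eta\sigma^{\beta'-\beta-2}\leq CB\Big(\frac r{s\sigma}\Big)^{\beta}\NN\sigma^{\beta'-2},\qquad\text{that is,}\qquad\eta\leq CB\NN(r/s)^{\beta}.
\]
Take $\eta$ to be twice this bound. Then $\sigma\leq Cr/s$, and \eqref{layer} gives $v-w\leq CB\NN s^{2}(r/s)^{\beta}$ throughout $Q_s(z)$. On the other hand, Lemma \ref{bar}(a) applied to $w-\phi+\ell t$ gives $(v-w)(z)=(\phi-w)(z)\geq c\ell s^{2}$ if $\ell\geq0$. This proves $J$.

For the last claim, extend $g$ to a Lipschitz function on $D_T$. Lemma \ref{bdry} gives $|u-g|\leq C\sigma^{\beta'}$ and $v\leq g+C\sigma^{\beta'}$. So \eqref{layer} holds in $D_T$ with $w=u$, $s=1$ and $\NN=C$, and the same argument applies.

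\smallskip
\noindent\emph{Step 3. For each small $\rho$ there is $\theta_{\rho}>0$ such that, if $\theta\leq\theta_\rho$, then $J(\rho s,\theta)$ implies $I(s,C\rho\theta)$.}

Let $w,q,\ell$ be as in $I$, with $z=0$. We can write $w=P_0+ns^{2}\hat w(x/s,t/s^{2})$, where $P_0$ is caloric, $|\hat w|\leq1$, and $s(1+|D^{2}P_0|)\leq n\leq C\NN(w,Q_{s})$. The function $\hat w$ solves the equation with operator $n^{-1}(H(D^{2}P_0+n\,\cdot)-H(D^{2}P_0))$. Let $\Psi$ be its barrier from Lemma \ref{gain}. Choose $C_2$ so that $\Theta=\Psi+C_{2}(|x|^{2}-t)$ exceeds $\Theta(0)$ on $\overline Q_{1/2}\setminus Q_{1/4}$. For $0<\eta\leq\rho^4$, set
\[
\phi=w+q+\eta ns^{2}\Theta(x/s,t/s^{2}).
\]
Then $v-\phi$ attains its maximum over $\overline Q_{s/2}$ at a point $z'\in Q_{s/4}$. So $\phi$ is a test function in $Q_{\rho s}(z')$. With the number $\Gamma$ attached to this point, Lemma \ref{gain} gives
\begin{gather*}
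\phi_{t}-H(D^{2}\phi)\geq\ell+\eta n(\Gamma-C)\quad\text{in }Q_{\rho s}(z'),\\
\NN(\phi,Q_{\rho s}(z'))\leq C_{3}\rho n(\Gamma+1)+CK_{1}\ell+C_{\rho}\eta n.
\end{gather*}
Choose $\eta=C_{3}\rho\theta$ and apply $J(\rho s,\theta)$. The terms containing $\Gamma$ cancel, leaving
\[
\ell\leq C\eta n+\theta(CK_{1}\ell+C_{\rho}\eta n).
\]
If $\theta_\rho$ is small, then $\eta\leq\rho^4$ and this inequality gives $\ell\leq C\rho\theta n$.

\smallskip
\noindent\emph{Step 4. Conclusion.}
Let $B\geq1$ be the least constant such that $I(s,B(r/s)^{\gamma})$ holds for all $2r\leq s\leq1$. It is finite by Step 1. By Steps 1 and 2, $J(s,\theta(s))$ holds with
\[
\theta(s)=C\min\{(r/s)^{\alpha_{0}},\ B(r/s)^{\gamma}\}.
\]
If $s/r$ exceeds a constant depending on $\rho$, then $\rho s\geq2r$ and $\theta(\rho s)\leq\theta_{\rho}$. Step 3 then gives $I(s,C\rho^{1-\gamma}B(r/s)^{\gamma})$. For the remaining $s$, Step 1 gives $I(s,C_{\rho}(r/s)^{\gamma})$. Fix $\rho$ with $C\rho^{1-\gamma}\leq\frac12$. Then $B\leq\max\{1,B/2,C_{\rho}\}$, so $B\leq C$. The last claim of Step 2 completes the proof. \qed

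\section{An Error Estimate for General Operators}
The argument in this appendix follows \cite{CS,AS,Tu}. It uses Daniel's $W^{3,\epsilon}$ estimate \cite[Theorem 1.2]{Da}, in the following form. Suppose that $u_{t}=H(D^{2}u)$ in $B_{1}\times(-\frac34,\frac14)$ and $|u|+|H(0)|\leq1$. Then, outside a subset of $Q_{1/4}$ of measure at most $C\kappa^{-c}$, each $z\in Q_{1/4}$ admits a paraboloid $P$ with
\begin{equation}\label{cubic}
|u-P|\leq\kappa\,d(\cdot,z)^{3}\quad\text{in }Q_{1/4}(z).
\end{equation}
Here $C,c$ are universal. Such a $P$ is caloric, and $|D^{2}P|\leq C(1+\kappa)$.

\begin{proposition}\label{general}
There is a universal $c_{0}>0$ with the following property. Let $v$ be continuous and satisfy \eqref{approx} in $Q_{1}$, let $u_{t}=H(D^{2}u)$ in $Q_{1}$, and let $|u|,|v|,|H(0)|\leq K$. If $v-u-\ell t$ attains its maximum over $\overline Q_{1}$ at the origin, then $\ell\leq Cr^{c_{0}}$, where $C=C(d,\lambda,\Lambda,K)$.
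\end{proposition}
\begin{proof}
We may assume that $v(0)=u(0)$ and that $r$ is small. Decreasing $\ell$ preserves the hypothesis. So it is enough to reach a contradiction when $\ell=r^{c_{0}}$. Continue $u$ forward in time, as in Lemma \ref{gain}.

Let $q=\ell t/2+c\ell|x|^{2}$, with $c$ so small that $q_{t}-\MM^{+}(D^{2}q)\geq\ell/4$. Using the Euclidean norm of $\RR^{d+1}$, define
\[
v^{\theta}(z)=\max_{\zeta\in\overline Q_{1/2}}\{v(\zeta)-|\zeta-z|^{2}/\theta\},\qquad w=u+q-v^{\theta}.
\]
We have $v\leq u+\ell t$, and $[u]_{Q_{1/2}}\leq C$ by (R3). Hence $v^{\theta}\leq u+\ell t+C\theta^{1/3}$ in $\overline Q_{1/4}$. Take $\theta$ to be a small multiple of $\ell^{3}$. Then $w\geq c\ell$ on $\partial_{p}Q_{1/4}$, while $w(0)\leq0$.

The function $w$ is an infimum of members of $\overline S(-C/\theta)$, so it belongs to this class. By (R1), its contact set in $Q_{1/4}$ has measure at least $c(\ell\theta)^{d+1}$. If $c_{0}$ is small, there is therefore a contact point $z$ with $Q_{r}(z)\subset Q_{1/4}$ at which \eqref{cubic} holds with $\kappa=C\ell^{-C_4}$, for a universal $C_4$.

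Let $a$ be the affine function touching $w$ at $z$, and let $\zeta$ attain the maximum in $v^{\theta}(z)$. Then $|\zeta-z|\leq C\sqrt\theta$, so $\overline Q_r(\zeta)\subset\overline Q_{1/2}$. It follows that $v(\zeta+\cdot)-(u+q-a)(z+\cdot)$ attains its maximum over $\overline Q_{r}$ at the origin. Applying \eqref{approx} at $\zeta$ with the corresponding translate of $P+q-a$ gives $\ell/4\leq C\kappa r$. This is impossible for small $r$ if $c_{0}(1+C_4)<1$.
\end{proof}

\end{document}
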